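# The Complexity of the Gromov–Hausdorff Distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether the Gromov–Hausdorff distance of two simple polygons with integer coordinates is at most a given threshold. The problem is $\Pi^0_1$-complete, that is, exactly as hard as deciding that a Turing machine runs forever. This remains true if one polygon is fixed and only a single vertex of the other one moves. It follows that the Gromov–Hausdorff distance is not a semi-algebraic function of the vertices and admits no computable separation bound.

## 1 Introduction

There are two standard ways to measure how much two shapes differ. The Hausdorff distance compares them as they lie in space. The Gromov–Hausdorff distance ignores their position and compares only the distances within each shape. The latter is a basic notion of metric geometry [3] and a foundation of non-rigid shape matching [9].

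Jungeblut, Kleist and Miltzow [4] determined the complexity of the Hausdorff distance for semi-algebraic sets. That problem is hard but decidable, and it takes polynomial time in every fixed dimension. Here we determine the complexity of the Gromov–Hausdorff distance for the same inputs. It is undecidable, already for two polygons in the plane.

### 1.1 Problem Definition

Let $A,B\subseteq\mathbb R^n$ be non-empty and compact, with the Euclidean metric. The *distortion* of a set of pairs $R\subseteq A\times B$ is

$$\operatorname{dis}R:=\sup_{(a,b),(a',b')\in R}\bigl|\,\|a-a'\|-\|b-b'\|\,\bigr|.$$

We call $R$ a *correspondence* if every point of $A$ and every point of $B$ occurs in some pair. The *Gromov–Hausdorff distance* is

$$d_{GH}(A,B):=\tfrac12\inf\{\operatorname{dis}R \mid R\text{ is a correspondence}\}.$$

Equivalently, it is the infimum of the Hausdorff distances between isometric copies of $A$ and $B$ in any metric space [3, Theorem 7.3.25].

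### 1.2 Polygons and Semi-Algebraic Sets

As in [4], an input set is given by a quantifier-free formula over polynomial inequalities with integer coefficients. Our hard instances are much simpler. They are *simple polygons*: closed regions of the plane, each bounded by one closed polygonal curve without self-intersections. Distances are always measured in the plane, not along paths inside the polygon.

### 1.3 Concrete Example

The following observation drives our reduction. Take $a=(0,0)$ and $a'=(\ell,\zeta)$ with $\ell>0$. Match $a$ with itself and $a'$ with $a'+(1,0)$. These two pairs have distortion

$$\sqrt{(\ell+1)^2+\zeta^2}-\sqrt{\ell^2+\zeta^2}.$$

This equals $1$ for $\zeta=0$ and is smaller otherwise. Thus, at threshold $1$, a point constrains only those distant points that lie on one particular line through it. Two short segments that are far apart are coupled point by point, as if by parallel rays of light.

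### 1.4 Algorithmic Complexity

The Hausdorff distance is defined by quantifying over points, so Tarski's decision procedure applies to it. The Gromov–Hausdorff distance quantifies over sets of points. One can still approximate it by finite samples, and hence confirm $d_{GH}(A,B)>t$ whenever this is true.

Problems whose no-instances can be confirmed by an algorithm form the class $\Pi^0_1$. Their complements form the class $\Sigma^0_1$. Completeness refers to computable many-one reductions.

### 1.5 Problem and Results

The problem GROMOV–HAUSDORFF asks, for non-empty compact semi-algebraic sets $A,B$ and $t\in\mathbb N$, whether $d_{GH}(A,B)\le t$.

**Theorem 1.** GROMOV–HAUSDORFF *is $\Pi^0_1$-complete. It remains so for simple polygons in the plane with integer coordinates.*

The hardness does not depend on a growing number of vertices.

**Theorem 2.** *There are simple polygons $B$ and $A_x\supseteq B$, for $x\in[0,1]$, with the following properties.*

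1. *One vertex of $A_x$ is an affine function of $x$ with rational coefficients. All other vertices of $A_x$ and $B$ are fixed rational points.*
2. *The set $\{m\in\mathbb N\mid d_{GH}(A_{2^{-m}},B)\le\frac12\}$ is $\Pi^0_1$-complete.*

Two structural properties underlie the analysis of the Hausdorff distance in [4]: first-order definability, and effective lower bounds on positive quantities. Both fail here.

**Corollary 3.** *For some fixed $N$, the Gromov–Hausdorff distance of two polygons with at most $N$ vertices is not a semi-algebraic function of their coordinates. It is not definable in any o-minimal expansion of the real field.*

**Corollary 4.** *There is no computable function $f$ such that, for all polygonal instances of bit length $L$, the inequality $d_{GH}(A,B)>t$ implies $d_{GH}(A,B)\ge t+1/f(L)$.*

The result also covers two common variants. The *modified* Gromov–Hausdorff distance of Mémoli [8] optimizes a map $A\to B$ and a map $B\to A$ separately. It is half of the larger of the two infimal distortions.

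**Corollary 5.** *Theorem 2 also holds for the boundary curves of the polygons, and for the modified Gromov–Hausdorff distance.*

All these statements concern exact comparison. Approximation to any prescribed accuracy remains computable. Our polygons are highly degenerate, and we have not tried to keep their number of vertices small.

### 1.6 Related Work

**The Hausdorff distance.** For simplicial complexes in fixed dimension it can be computed in polynomial time [2]. For semi-algebraic sets, the decision problem is $\forall\exists_<\mathbb R$-complete [4]. Schaefer and Štefankovič [13] showed that this class equals $\forall\exists\mathbb R$. Meiburg [6] recently placed $\exists\mathbb R$ in the counting hierarchy, and a preprint by OpenAI [11] does the same for two quantifier blocks, which covers the Hausdorff problem.

**The Gromov–Hausdorff distance.** The lower bounds we know of are NP-hardness results. They exclude approximation factors below $3$ for finite metric spaces and for metric trees [1, 14]. For subsets of Euclidean space, Mémoli [7] compared $d_{GH}$ with the Hausdorff distance minimized over isometries, which is a semi-algebraic function of the vertices. Majhi, Vitter and Wenk [5] gave a $5/4$-approximation on the real line. We are not aware of an earlier undecidability result.

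**Borrowed ideas.** Storing two counters in the exponents of $2$ and $3$ goes back to Minsky [10]. Simulating a machine by rays and mirrors appears in the work of Reif, Tygar and Yoshida [12] on ray tracing in three dimensions. Our instances contain no actual rays. Their role is played by the tight constraints of Section 1.3.

### 1.7 Techniques and Proof Overview

We obtain $A$ from $B$ by attaching thin *fingers*. A correspondence of distortion at most $1$ must match the end of each finger with a nearby edge of $B$, and it may slide along that edge. By Section 1.3, fingers constrain each other along thin *beams*. At each position across a beam, the correspondence either has some slack or is *blocked*.

A *mirror* passes a blocked position from one beam to the next and rescales it. A *gate* is a finger with two edges of $B$ to choose from. It passes a blocked position on only if both choices are blocked. With these two devices we simulate a two-counter machine, storing counter values $(i,j)$ at position $2^{-i}3^{-j}$. If the machine halts, then a position is blocked at which slack is required.

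The main difficulty is the converse. If the machine runs forever, we must match a continuum of points, and infinitely many positions may be blocked. Slack can only grow quadratically with the distance from a blocked position, and blocked positions come arbitrarily close to each other. We resolve this with slack functions that vanish to fourth order at position $0$, and with mirrors that amplify slack.

### 1.8 Organization

Section 2 treats correspondences and counter machines. Section 3 provides the planar geometry. Section 4 proves Theorem 2, Section 5 proves membership in $\Pi^0_1$, and Section 6 derives the corollaries. Section 7 lists open problems.

## 2 Preliminaries

### 2.1 Correspondences

**Lemma 6.** *If $d_{GH}(A,B)\le\frac12$, then some correspondence has distortion at most $1$.*

*Proof.* Take correspondences whose distortions tend to $2d_{GH}(A,B)$. Passing to closures does not change the distortions. A subsequence of the closures converges in the Hausdorff metric on compact subsets of $A\times B$. The limit is a correspondence of distortion at most $1$. ∎

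### 2.2 Counter Machines and Rule Systems

A *two-counter machine* has finitely many states, each with one instruction. An instruction halts, or increments a counter, or tests a counter for zero and decrements it if it is positive. There is a fixed machine for which the set of $m$ such that it halts from counter values $(m,0)$ is $\Sigma^0_1$-complete [10, Chapter 14]. We may assume that it empties both counters before entering its only halting state.

A *rule system* has finitely many variables, among them $\mathrm{One}$, $\mathrm{Start}$ and $\mathrm{Halt}$. It has finitely many rules

$$S\supseteq\lambda\,(P\cap Q),\qquad \lambda\in\{\tfrac13,\tfrac12,1,2,3\},$$

where $P,Q,S$ are variables. On input $m$, we assign to the variables the least sets $Z_P\subseteq\mathbb R$ that satisfy all rules together with $1\in Z_{\mathrm{One}}$ and $2^{-m}\in Z_{\mathrm{Start}}$.

**Lemma 7.** *There is a rule system such that, on every input, all $Z_P$ consist of unit fractions $1,\frac12,\frac13,\dots$, and such that $\{m\mid 1\in Z_{\mathrm{Halt}}\}$ is $\Sigma^0_1$-complete.*

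*Proof.* We encode counter values $(i,j)$ as $2^{-i}3^{-j}$ and write $P$ for $P\cap P$. The rules

$$O\supseteq\mathrm{One},\qquad O\supseteq\tfrac13O,\qquad O^+\supseteq\tfrac12O,\qquad O^+\supseteq\tfrac12O^+$$

generate the codes with $i=0$ in $O$ and those with $i>0$ in $O^+$.

Introduce a variable for every state, where $\mathrm{Start}$ and $\mathrm{Halt}$ are the initial and the halting state. Incrementing the first counter in state $P$ and moving to $S$ becomes $S\supseteq\frac12P$. Testing it and moving to $S$ or $S'$ becomes $S\supseteq P\cap O$ and $S'\supseteq2(P\cap O^+)$. The second counter is treated in the same way, with $2$ and $3$ exchanged.

By induction, the set of each state consists exactly of the codes with which the machine visits that state. ∎

We fix this system. For a set $Z$ of unit fractions and $x\in[0,3]$, define the *slack function*

$$\psi_Z(x):=\min\{\operatorname{dist}(x,Z),\ x^2/8\},$$

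where $\operatorname{dist}(x,\emptyset)=\infty$. It is $1$-Lipschitz, bounded by $2$, and vanishes on $Z$. If $1\notin Z$, then $\psi_Z(1)=\frac18$.

**Lemma 8.** *Let $Y,Z$ be sets of unit fractions and $x\in[0,1]$.*

1. *If $0<\lambda\le3$ and $\lambda Y\subseteq Z$, then $\psi_Z(\lambda x)\le9\psi_Y(x)$.*
2. $\psi_{Y\cap Z}(x)\le\max\{\psi_Y(x),\psi_Z(x)\}$.

*Proof.* For (1), the distance term grows by a factor of at most $\lambda$, and the quadratic term by $\lambda^2$.

For (2), we may assume that the maximum is less than $x^2/8$. Then $x>0$, and the nearest points $y\in Y$ and $z\in Z$ exist and exceed $7x/8$. Hence $|y-z|<x^2/4<yz$. Distinct unit fractions differ by at least their product. So $y=z\in Y\cap Z$, and the claim follows. ∎

## 3 Toolbox for Planar Correspondences

### 3.1 The Skeleton

Our devices will sit near fourteen *sites* $p_k$. A device at site $k$ is matched with a displacement close to a vector $u_k$. Consecutive sites must interact, and no others may.

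Indices are taken modulo $14$. We write $y^\perp$ for $y$ rotated by $90^\circ$, and put

$$e_k:=u_{k+1}-u_k,\qquad t_k:=(-1)^ke_k^\perp,\qquad\gamma_k:=-\langle e_{k-1},e_k\rangle.$$

**Lemma 9.** *There are $u_0,\dots,u_{13},p_0,\dots,p_{13},v_*\in\mathbb Q^2$ with the following properties.*

1. *We have $\|e_k\|=1$, $\|u_k\|<\frac23$ and $0<\gamma_k<1$ for all $k$, and $0.4<\gamma_1<0.6$.*
2. *Each $p_{k+1}-p_k$ is a positive multiple of $e_k$, and $p_0=p_7$.*
3. *If $j\ne k\pm1$, then $\|u_j-u_k\|<1$ or $|\langle u_j-u_k,\,p_j-p_k\rangle|<\|p_j-p_k\|$.*
4. *We have $\langle v_*,t_{13}\rangle=\langle v_*,t_0\rangle>0$ and $\langle v_*,t_6\rangle=\langle v_*,t_7\rangle>0$.*

*The vectors $u_0$ and $u_7$ point in nearly opposite directions.*

*Proof.* We perturb a degenerate model. Let

$$E=(0,0),\quad F=(\tfrac{\sqrt3}2,\tfrac12),\quad G=(\tfrac{\sqrt3}2,-\tfrac12),\quad H=(1,0).$$

The pairs $EF$, $FG$, $GE$ and $EH$ have distance $1$, and the other two pairs are closer. The model is given by the following table, where $p_k=(\sqrt3X,Y)$.

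| $k$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| $u_k$ | $E$ | $F$ | $G$ | $E$ | $F$ | $G$ | $E$ | $H$ | $E$ | $F$ | $G$ | $E$ | $F$ | $G$ |
| $X$ | 0 | 1 | 1 | −3 | 2 | 2 | −1 | 0 | −10 | 20 | 20 | −30 | 10 | 10 |
| $Y$ | 0 | 1 | −3 | 1 | 6 | −3 | 0 | 0 | 0 | 30 | −60 | −10 | 30 | −10 |

Property (2) holds. For (3), only pairs with $\|u_j-u_k\|=1$ matter, and such a pair fails only if $p_j-p_k$ is parallel to $u_j-u_k$. For the pairs $EF$, $FG$, $GE$ and $EH$, this means equal values of $Y-X$, $X$, $X+Y$ and $Y$, respectively. The table shows that this happens only for consecutive indices and for $\{0,7\}$.

Moreover, $\gamma_7=1$ and $\gamma_6=\gamma_8=\sqrt3/2$, and all other $\gamma_k$ equal $\frac12$. All $u_k$ are within distance $1/\sqrt3<\frac23$ of the point $(1/\sqrt3,0)$.

Now we perturb. Keep $u_0=p_0=0$ and $e_6=(1,0)$. As $e_0$ and $e_1$ are not parallel, we can turn them slightly so that $z:=e_0+\dots+e_6$ equals $(1-\theta,\theta)$ for a small $\theta>0$. Rational points are dense on the unit circle. So we can then make $e_0,\dots,e_5$ rational while keeping $z$ shorter than $1$, nearly horizontal, and not exactly horizontal. This defines $u_1,\dots,u_7=z$.

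Choose rational lengths near the old ones for the steps $p_{k+1}-p_k$ with $2\le k\le6$. Then solve $p_7=0$ for the first two lengths. Let $J$ be the reflection in the line $\mathbb Rz$, which is rational. For $1\le k\le6$, put

$$u_{14-k}:=Ju_k,\qquad p_{14-k}:=10Jp_k.$$

The model satisfies the same relations with the horizontal axis in place of $\mathbb Rz$. Hence the new data are close to the model, and all its strict inequalities persist.

We have $e_{13-k}=-Je_k$ for $0\le k\le6$, which gives (2). The two defects of the model are gone: $\|u_7-u_0\|<1$, and $\gamma_7<1$ because $e_6$ is not parallel to $z$. For $v_*:=z^\perp$ we get $\langle v_*,t_k\rangle=(-1)^k\langle z,e_k\rangle$, which gives (4). Finally, translate all $u_k$ by a rational vector close to $(-1/\sqrt3,0)$. ∎

Since $2\langle u_{k+1},e_k\rangle=1+\|u_{k+1}\|^2-\|u_k\|^2$, and symmetrically for $u_k$, we obtain

$$\langle u_k,e_{k-1}\rangle>\tfrac5{18},\qquad\langle u_k,e_k\rangle<-\tfrac5{18}.\tag{1}$$

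### 3.2 Mirrors and Wires

**Lemma 10.** *Let $\gamma_k<\rho<1/\gamma_k$, and let $v$ satisfy $\langle v,t_k\rangle=\rho\langle v,t_{k-1}\rangle\ne0$. Then*

$$\langle v,e_k\rangle=\kappa\,\langle v,e_{k-1}\rangle\neq0,\qquad\text{where }\ \kappa=\frac{1-\gamma_k\rho}{\rho-\gamma_k}>0.$$

*Proof.* The orthonormal bases $(e_{k-1},t_{k-1})$ and $(-e_k,t_k)$ have the same orientation. So for some $\sigma$ with $\sigma^2=1-\gamma_k^2$ we have

$$-e_k=\gamma_ke_{k-1}+\sigma t_{k-1},\qquad t_k=-\sigma e_{k-1}+\gamma_kt_{k-1}.$$

Normalize $v$ so that $\langle v,t_{k-1}\rangle=1$. The second equation gives $\langle v,e_{k-1}\rangle=(\gamma_k-\rho)/\sigma$. The first then gives $\langle v,e_k\rangle=(\gamma_k\rho-1)/\sigma$. ∎

A *mirror* is specified by a site $k$ and a rational *ratio* $\rho$ as in Lemma 10. We call $\kappa$ its *gain*. Ratio $1$ has gain $1$. In particular, $v_*$ has gain $1$ at both sites $0$ and $7$.

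A *wire* is a sequence of mirrors at consecutive sites. It may go around the skeleton many times. Its ratio and its gain are the products over its mirrors.

**Lemma 11.** *Given a first site, a last site and a rational $\rho>0$, there is an $N\ge2$ such that wires with these end sites, $N$ mirrors and ratio $\rho$ exist with arbitrarily large gain.*

*Proof.* Choose $q$ such that every rational number in $[\rho,3\rho]$ is a product of $q$ rational numbers from $[\frac23,\frac32]$. Let the wire visit site $1$ at least $q+1$ times.

At one visit, use a ratio $\rho_1$ slightly above $\gamma_1$. At $q$ further visits, use ratios from $[\frac23,\frac32]$ with product $\rho/\rho_1$. Use ratio $1$ everywhere else. The first gain tends to infinity as $\rho_1\to\gamma_1$, while the others are bounded away from zero. ∎

### 3.3 Pinning Correspondences

Let $T$ be the triangle with corners $m_0=(0,0)$, $m_1=(3X,0)$ and $m_2=(0,4X)$.

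**Lemma 12.** *There is an absolute constant $r\geq 2$ such that the following holds for all $X\ge r$. Let $R\subseteq T\times T$ have distortion at most $1$ and contain pairs $(m_j,b_j)$ for $j=0,1,2$. Then $\|a-b\|\le r$ for all $(a,b)\in R$.*

*Proof.* Write $b_1=\sum\alpha_im_i$ and $b_2=\sum\beta_jm_j$ as convex combinations. Then

$$5X-1\le\|b_1-b_2\|\le4X+X(\alpha_1\beta_2+\alpha_2\beta_1).$$

So both $\max\{\alpha_1,\alpha_2\}$ and $\max\{\beta_1,\beta_2\}$ are at least $1-1/X$. Hence $b_1,b_2$ are within distance $5$ of $m_1,m_2$, in some order.

The distances from $b_0$ to $m_1,m_2$ are therefore $3X\pm6$ and $4X\pm6$, in the same order. The corresponding circles cross at right angles, in the points

$$(0,0),\quad(\tfrac{96}{25}X,\tfrac{72}{25}X),\quad(3X,4X),\quad(-\tfrac{21}{25}X,\tfrac{28}{25}X).$$

Thus $b_0$ is within $O(1)$ of one of these points. The last three have distance at least $X/2$ from $T$. For large $X$ we conclude that $\|b_j-m_j\|=O(1)$ for all $j$.

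For $(a,b)\in R$, the numbers $\|a-m_j\|^2$ and $\|b-m_j\|^2$ now differ by $O(X)$. The first coordinate of $a$ is $(\|a-m_0\|^2-\|a-m_1\|^2+9X^2)/6X$, and a similar formula gives the second. So $\|a-b\|=O(1)$. ∎

## 4 $\Pi^0_1$-Hardness of GROMOV–HAUSDORFF

We construct the polygons of Theorem 2 and show that $d_{GH}(A_{2^{-m}},B)\le\frac12$ if and only if $1\notin Z_{\mathrm{Halt}}$ on input $m$. By Lemma 7, this proves the theorem.

The construction has three positive rational parameters, chosen in this order: a large $M$, a small $\varepsilon$, and a small $\omega$. None of them depends on $m$. Constants hidden in $O(\omega)$ may depend on $M$ and $\varepsilon$.

### 4.1 Constructing the Instance

**The network.** The network consists of *beams* and *devices*. Each beam has a *class* $k$ and a *width* $w>0$. A device at site $k$ has an *in-beam* of class $k-1$ and an *out-beam* of class $k$.

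For each variable of the rule system, create a beam of class $1$ and width $1$.

For each rule $S\supseteq\lambda(P\cap Q)$, create a *gate*. It sits at both sites $0$ and $7$, and it has four new beams $\beta_{13},\beta_0,\beta_6,\beta_7$. Here $\beta_k$ has class $k$ and width $\langle v_*,t_k\rangle$. Add four wires:

- two *input wires*, from the beam of $P$ to $\beta_{13}$ and from the beam of $Q$ to $\beta_6$;
- two *output wires*, from $\beta_0$ and from $\beta_7$ to the beam of $S$.

A wire from a beam of width $w$ to a beam of width $w'$ gets ratio $w'/w$ if it is an input wire, and ratio $\lambda w'/w$ otherwise. By Lemma 11, we can give it gain at least $81\cdot8^N$, where $N$ is its number of mirrors. Consecutive mirrors are joined by new *internal* beams. The width of an internal beam is that of the preceding beam times the ratio of the mirror between them.

Finally, add two *seeds* at site $1$, whose out-beams are those of $\mathrm{One}$ and $\mathrm{Start}$. Add a *stop* at site $2$, whose in-beam is that of $\mathrm{Halt}$. Each of these three devices gets a new *dummy* beam as its other beam.

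**The layout.** A beam of class $k$ is drawn as a line $\langle y-Mp_k,t_k\rangle=o$ with a rational *offset* $o$. This line is parallel to $e_k$. The *coordinate* of a point $y$ with respect to the beam is

$$\frac{\langle y-Mp_k,t_k\rangle-o}{\varepsilon w}.$$

The *center* of a device at site $k$ is the common point of its beams. It has the form $c=Mp_k+c'$, where $c'$ depends linearly on the offsets and not on $M$. For a gate we choose $c'$ freely and let it determine the four offsets. All other offsets are free.

Every device other than a gate has an internal or dummy beam, and no other device with the same $p_k$ uses this beam. Hence, for generic choices, beams of the same class have distinct offsets, and devices with the same $p_k$ have distinct centers. We scale all offsets and take $M$ large. Then beams of the same class are at least $1$ apart, and centers are at least $2r+10$ apart.

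Each device also has a *direction* $v$, and we write $a(x):=c+xv$.

- For a gate, $v=\varepsilon v_*$.
- For a seed or the stop, $v=\varepsilon t_1$.
- For a mirror at site $k$ with ratio $\rho$ whose in-beam has width $w$, the vector $v$ is defined by $\langle v,t_{k-1}\rangle=\varepsilon w$ and $\langle v,t_k\rangle=\varepsilon\rho w$.

Then $a(x)$ has coordinate $x$ on each non-dummy beam of its device, with one exception. At the last mirror of an output wire, its coordinate on the out-beam is $\lambda x$.

**The polygons.** The *probe* of a mirror or gate is the segment $\{a(x)\mid0\le x\le1\}$. The probe of the stop, and that of the seed of $\mathrm{One}$, is the single point $a(1)$. The probe of the seed of $\mathrm{Start}$ is the single point $a(x_0)$, where $x_0\in[0,1]$ is the parameter of the family.

A device at site $k$ has a *strip of type $k$*,

$$\{c+sv+\tau u_k\mid-1\le s\le2,\ \tau\ge1\}.$$

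So a gate has two strips, of types $0$ and $7$. For the stop, we replace $\tau\ge1$ by $\tau\ge1+\omega/100$. The short edge of a strip is its *tip*. By (1) and Lemma 10, the vectors $v$ and $u_k$ are linearly independent.

The *finger* of a device is the convex hull of its probe and the part $0\le s\le1$ of its tip. For a gate we use the tip of type $0$. For small $\varepsilon$, this finger misses the strip of type $7$.

Let $T$ be a large rational translate of the triangle of Lemma 12 that contains all centers far in its interior. Choose a simple polygon $B\subseteq T$ with rational vertices such that

- $B$ contains the three corners of $T$, and
- within distance $r+1$ of each center, $B$ coincides with the union of the strips of that device.

To obtain $B$, cut off each strip at distance about $r+2$ from its center. Then join the cut ends and the corners of $T$ by a thickened polygonal tree that avoids the disks of radius $r+1$ around the centers.

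Let $A_{x_0}$ be the union of $B$ and all fingers. Each finger is a parallelogram or triangle that meets $B$ in exactly one of its sides. So $A_{x_0}$ is a simple polygon, and only its vertex $a(x_0)$ depends on $x_0$. From now on, $A:=A_{2^{-m}}$.

### 4.2 Halting Implies Large Distance

Suppose that $1\in Z_{\mathrm{Halt}}$ and $d_{GH}(A,B)\le\frac12$. Let $R$ be a correspondence as in Lemma 6.

Consider a pair $(a,b)\in R$ with $a$ on a probe. By Lemma 12, the point $b$ lies in a strip of the same device. If this strip has type $k$, we say that the pair has type $k$. Its in-beam and out-beam are the beams of the device of classes $k-1$ and $k$. We define

$$\delta:=b-a-u_k,\qquad\mathrm{in}:=\langle\delta,e_{k-1}\rangle,\qquad\mathrm{out}:=\langle\delta,e_k\rangle.$$

Here $\delta=sv+\tau u_k$ for some $s\in\mathbb R$ and $\tau\ge0$. So (1) and Lemma 10 give the following.

- For a mirror or gate with gain $\kappa$, we have $\mathrm{out}\le\kappa\cdot\mathrm{in}$.
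- For a seed, $\mathrm{out}\le0$, because $v\perp e_1$.
- For the stop, $\mathrm{in}>0$, because $v\perp e_1$ and $\tau\ge\omega/100$.

Call a beam *blocked at $\xi$* if it is the out-beam of a pair $(a,b)$ with $\mathrm{out}\le0$ in which $a$ has coordinate $\xi$.

Let $k$ be the class of such a beam. Let $(a',b')$ be any pair that has it as in-beam and also has coordinate $\xi$. Then $a'-a=\ell e_k$ with $\ell>0$, and therefore

$$\ell+1+\mathrm{in}'-\mathrm{out}=\langle b'-b,e_k\rangle\le\|b'-b\|\le\ell+1.$$

Thus $\mathrm{in}'\le\mathrm{out}\le0$.

We claim that the beam of each variable $P$ is blocked at every $x\in Z_P$. The seeds provide the two initial elements. Now consider a rule $S\supseteq\lambda(P\cap Q)$, and suppose that the beams of $P$ and $Q$ are blocked at $x\in(0,1]$.

Every probe point has a partner in $R$, so the blockage passes through each mirror of the two input wires. Hence $\beta_{13}$ and $\beta_6$ are blocked at $x$. The point $a(x)$ of the gate has a partner, of type $0$ or $7$. In either case, this pair has $\mathrm{in}\le0$ and thus $\mathrm{out}\le0$. So $\beta_0$ or $\beta_7$ is blocked at $x$. Following the corresponding output wire, the beam of $S$ is blocked at $\lambda x$. The claim follows by induction.

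In particular, the beam of $\mathrm{Halt}$ is blocked at $1$. This forces $\mathrm{in}\le0$ at the stop, a contradiction. ∎

### 4.3 Non-Halting Implies Small Distance

Suppose that $1\notin Z_{\mathrm{Halt}}$. We construct a correspondence of distortion at most $1$.

It contains $(b,b)$ for all $b\in B$. In addition, it contains one *finger pair* $(y,b)$ for each point $y$ of a finger. Write

$$y=a(x)+\tau\tilde u,\qquad 0\le\tau\le1,$$

where $a(x)$ lies on the probe and $\tilde u$ leads from $a(x)$ to the tip to which the finger is attached. If that tip has type $j$, then $\tilde u=u_j$ for a parallelogram, and $\tilde u=u_j+O(\varepsilon+\omega)$ for a triangle.

The partner of $y$ will be a point

$$b=a(x)+u_k+\delta,\qquad\|\delta\|=O(\omega),$$

on a tip of some type $k$ of the same device. We say that the pair has type $k$. We will have $k=j$, except for some gate pairs with $\tau=O(\omega)$. Put $\hat\tau:=-\tau/4$ if $k=j$, and $\hat\tau:=\tau$ otherwise.

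**Step 1: Only consecutive types matter.** The *displacement* $b-y$ of a finger pair of type $k$ is arbitrarily close to the segment $[0,u_k]$ once $\varepsilon$ and $\omega$ are small. A pair $(b,b)$ has displacement $0$.

Two pairs whose displacements differ by at most $1$ have distortion at most $1$, by the triangle inequality. As $\|u_k\|<\frac23$, this covers all cases that involve a pair $(b,b)$. It also covers finger pairs of types $j,k$ with $\|u_j-u_k\|<1$.

In all remaining cases, we have finger pairs $(y,b)$ and $(y',b')$ of types $k$ and $j$ with $p_k\ne p_j$. Let $d$ be the unit vector from $p_k$ to $p_j$. As $M\to\infty$,

$$\|b'-b\|-\|y'-y\|=\langle(b'-y')-(b-y),\,d\rangle+o(1).$$

If $j\ne k\pm1$, then $\langle u_j,d\rangle$, $\langle u_k,d\rangle$ and $\langle u_j-u_k,d\rangle$ all have absolute value less than $1$, by Lemma 9. By convexity, the distortion is less than $1$ for suitable parameters. If $j=k+1$, then $d=e_k$, and by (1) the right-hand side exceeds $-1$.

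It remains to ensure that

$$\|b'-b\|\le\|y'-y\|+1\quad\text{for pairs of types $k$ and $k+1$.}\tag{2}$$

**Step 2: Linearization.** For two such pairs, write $\Delta:=a'(x')-a(x)=\ell e_k+\zeta t_k$. For large $M$, we have $\ell\ge1$, and the direction of $\Delta$ is close to $e_k$.

Project $y'-y$ onto the direction of $\Delta$. By (1) and $\frac5{18}>\frac14$, we get

$$\|y'-y\|\ge\|\Delta\|-\hat\tau-\hat\tau'.$$

Next, $b'-b=(\Delta+e_k)+(\delta'-\delta)$. For vectors $z\ne0$ and $z'$, we have

$$\|z+z'\|\le\|z\|+\frac{\langle z',z\rangle}{\|z\|}+\frac{\|z'\|^2}{2\|z\|}.$$

The unit vector in the direction of $\Delta+e_k$ differs from $e_k$ by at most $|\zeta|$. Hence

$$\|b'-b\|\le\|\Delta+e_k\|+\langle\delta'-\delta,e_k\rangle+|\zeta|\,\|\delta'-\delta\|+\tfrac12\|\delta'-\delta\|^2.$$

Finally,

$$\|\Delta\|+1-\|\Delta+e_k\|=\frac{2\zeta^2}{(\|\Delta\|+\ell)(\|\Delta\|+1+\|\Delta+e_k\|)}\ge2\mu\zeta^2,$$

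where $\mu>0$ depends only on the diameter of the layout.

We bound $|\zeta|\,\|\delta'-\delta\|$ by $\mu\zeta^2+\|\delta'-\delta\|^2/4\mu$. Put $C:=1+1/(2\mu)$, and define for each finger pair of type $k$

$$\mathrm{In}:=\langle\delta,e_{k-1}\rangle+C\|\delta\|^2+\hat\tau,\qquad\mathrm{Out}:=\langle\delta,e_k\rangle-C\|\delta\|^2-\hat\tau.$$

The three estimates combine to

$$\|b'-b\|-\|y'-y\|-1\le\mathrm{In}'-\mathrm{Out}-\mu\zeta^2.\tag{3}$$

**Step 3: Levels.** We assign to each non-dummy beam a function $h\ge0$ of its coordinate, called its *level*. Abbreviate $\psi_P:=\psi_{Z_P}$.

- The beam of a variable $P$ has level $\psi_P^2$.
- Consider the gate of a rule $S\supseteq\lambda(P\cap Q)$. Its beams $\beta_{13}$ and $\beta_6$ have levels $40\psi_P^2$ and $40\psi_Q^2$. Both $\beta_0$ and $\beta_7$ have level $g:=\psi_{Z_P\cap Z_Q}^2$.
- An internal beam has $\kappa/8$ times the level of the preceding beam, where $\kappa$ is the gain of the mirror between them.

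For a probe point $a(x)$, let $h_{\mathrm{in}}$ and $h_{\mathrm{out}}$ be the levels of the in-beam and the out-beam at its coordinates. Every mirror satisfies

$$8h_{\mathrm{out}}\le\kappa h_{\mathrm{in}}.\tag{4}$$

This holds by definition, except at the last mirror of a wire. There it follows from the gain $81\cdot8^N$, because the level at the end of a wire is at most $81$ times the level at its start. For output wires, this is Lemma 8(1).

All levels are bounded, and their square roots are $K$-Lipschitz, with bounds that do not depend on $m$. In particular,

$$h(\xi')\le2h(\xi)+2K^2(\xi'-\xi)^2.\tag{5}$$

**Step 4: Choosing the partners.** We choose the finger pairs so that, on all non-dummy beams,

$$\mathrm{In}\le\omega h_{\mathrm{in}},\qquad\mathrm{Out}\ge2\omega h_{\mathrm{out}}.\tag{6}$$

For a mirror or gate, *sliding by $s\ge0$* means choosing the multiple $\delta$ of $v$ with $\langle\delta,e_k\rangle=s$. By Lemma 10, we then have $\langle\delta,e_{k-1}\rangle=s/\kappa$. If $s=O(\omega)$ and $\omega$ is small, then $b$ lies on the tip and $C\|\delta\|^2\le\frac12\min\{s,s/\kappa\}$. Hence

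$$\mathrm{In}\le\frac{3s}{2\kappa}+\hat\tau,\qquad\mathrm{Out}\ge\frac s2-\hat\tau.$$

*Mirrors.* Slide by $4\omega h_{\mathrm{out}}$. Then (6) follows from (4) and $\hat\tau\le0$.

*Gates.* Here $\kappa=1$. We evaluate $g$, $\psi_P$ and $\psi_Q$ at $x$ and distinguish three cases.

1. If $\psi_P^2\ge g$, use type $0$ and slide by $4\omega g$. Then $\mathrm{In}\le6\omega g\le40\omega\psi_P^2$ and $\mathrm{Out}\ge2\omega g$.
2. If $\psi_P^2<g$ and $\tau\ge8\omega g$, use type $0$ and $\delta=0$. Then $\mathrm{In}\le0$ and $\mathrm{Out}=\tau/4\ge2\omega g$.
3. Otherwise, $\tau<8\omega g$, and $\psi_Q^2\ge g$ by Lemma 8(2). Use type $7$ and slide by $20\omega g$. Then $\mathrm{In}\le38\omega g\le40\omega\psi_Q^2$ and $\mathrm{Out}\ge10\omega g-\tau\ge2\omega g$.

*Seeds.* Use $\delta=0$. Then $\mathrm{Out}\ge0$. Also $h_{\mathrm{out}}=0$, because $1\in Z_{\mathrm{One}}$ and $2^{-m}\in Z_{\mathrm{Start}}$.

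*The stop.* Use $\delta=(\omega/100)u_2$. For small $\omega$, we get

$$\mathrm{In}\le\omega/100+O(\omega^2)\le\omega/64=\omega\psi_{\mathrm{Halt}}(1)^2.$$

This is the only place where we use $1\notin Z_{\mathrm{Halt}}$.

In all cases, and also on dummy beams, we have $\mathrm{In}\le O(\omega)$ and $\mathrm{Out}\ge-O(\omega)$.

**Step 5: Verifying (2).** Take finger pairs of types $k$ and $k+1$.

Suppose that the out-beam of the first is not the in-beam of the second. These beams are at least $1$ apart, so $|\zeta|\ge\frac12$ for small $\varepsilon$. The right-hand side of (3) is at most $O(\omega)-\mu/4$, which is negative for small $\omega$.

Otherwise the pairs share a non-dummy beam, with some width $w$ and level $h$. Let $\xi$ and $\xi'$ be the coordinates of their probe points, so that $\zeta=\varepsilon w(\xi'-\xi)$. By (6) and (5),

$$\mathrm{In}'-\mathrm{Out}\le\omega\bigl(h(\xi')-2h(\xi)\bigr)\le2\omega K^2(\xi'-\xi)^2\le\mu\zeta^2,$$

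provided that $2\omega K^2\le\mu\varepsilon^2w^2$.

Thus (2) holds, and the correspondence has distortion at most $1$. We have imposed finitely many conditions on $M$, $\varepsilon$ and $\omega$, none of which involves $m$. This completes the proof of Theorem 2. ∎

## 5 $\Pi^0_1$-Membership of GROMOV–HAUSDORFF

**Lemma 13.** *The Gromov–Hausdorff distance of two non-empty compact semi-algebraic sets can be computed to any prescribed accuracy.*

*Proof.* Let $\eta>0$ be rational. Search through finite sets of rational points until sets $A',B'$ are found that lie within Hausdorff distance $\eta$ of $A,B$. Each test is a sentence in the first-order theory of the reals, and hence decidable. The search ends by compactness.

By the triangle inequality, $d_{GH}(A',B')$ is within $2\eta$ of $d_{GH}(A,B)$. It can be approximated by trying all of the finitely many correspondences between $A'$ and $B'$. ∎

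*Proof of Theorem 1.* By Lemma 13, an algorithm can confirm $d_{GH}(A,B)>t$ whenever it holds. So the problem is in $\Pi^0_1$. For hardness, take $A_{2^{-m}}$ and $B$ from Theorem 2 and scale both by an even common denominator of their coordinates. This makes all coordinates and the threshold integers. ∎

## 6 Consequences

*Proof of Corollary 3.* A $\Pi^0_1$-complete set is infinite and has an infinite complement. So $\{x\in[0,1]\mid d_{GH}(A_x,B)\le\frac12\}$ contains infinitely many of the points $2^{-m}$ and misses infinitely many of them. It is therefore not a finite union of points and intervals. Every subset of $\mathbb R$ that is definable in an o-minimal structure is such a union. ∎

*Proof of Corollary 4.* Given such a function $f$, we could approximate $d_{GH}(A,B)$ within $1/(3f(L))$ by Lemma 13. This would decide the problem, contradicting Theorem 1. ∎

*Proof of Corollary 5.* Section 4.2 uses only that every probe point and every corner of $T$ has a partner in $B$. All these points lie on $\partial A$, so the argument applies to the boundary curves. It also applies to the modified distance. Indeed, as in Lemma 6, we can take a limit of the graphs of maps $A\to B$, and this limit gives every point of $A$ a partner.

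For the other direction, the modified distance is at most $d_{GH}$. For the boundary curves, restrict the correspondence of Section 4.3 to $\partial A\times\partial B$. Every point of $\partial A$ keeps a partner. A point of $\partial B$ can lose its partner only if it lies on the side along which a finger is attached. We match such a point with an endpoint of that side, which lies on $\partial A$. The new pairs have displacement $O(\varepsilon)$, so Step 1 covers them in the same way as the pairs $(b,b)$. ∎

## 7 Open Problems

Our polygons have long thin parts, and the gates rely on a point having two separate parts of $B$ nearby.

**Open Problem 1.** Is GROMOV–HAUSDORFF decidable for convex polygons?

Corollary 3 shows that the distance is not a semi-algebraic function, but it says nothing about individual values.

**Open Problem 2.** Can two polygons with integer coordinates have a transcendental Gromov–Hausdorff distance?

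For the Hausdorff distance, [4] also rules out efficient multiplicative approximation unless $\mathsf P=\forall\exists_<\mathbb R$. For the Gromov–Hausdorff distance, Lemma 13 gives only a brute-force algorithm, and the gap in our reduction can be arbitrarily small.

**Open Problem 3.** What is the complexity of approximating the Gromov–Hausdorff distance of two polygons, either within a constant factor or to $k$ bits?

## References

[1] P. K. Agarwal, K. Fox, A. Nath, A. Sidiropoulos and Y. Wang. Computing the Gromov–Hausdorff distance for metric trees. *ACM Transactions on Algorithms* 14, 2018.

[2] H. Alt, P. Braß, M. Godau, C. Knauer and C. Wenk. Computing the Hausdorff distance of geometric patterns and shapes. In *Discrete and Computational Geometry: The Goodman–Pollack Festschrift*, Springer, 2003.

[3] D. Burago, Y. Burago and S. Ivanov. *A Course in Metric Geometry*. American Mathematical Society, 2001.

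[4] P. Jungeblut, L. Kleist and T. Miltzow. The complexity of the Hausdorff distance. arXiv:2112.04343.

[5] S. Majhi, J. Vitter and C. Wenk. Approximating Gromov–Hausdorff distance in Euclidean space. *Computational Geometry* 116, 2024.

[6] A. Meiburg. $\exists\mathbb R\subseteq\mathsf{CH}$. arXiv:2610.10514, 2026.

[7] F. Mémoli. Gromov–Hausdorff distances in Euclidean spaces. *IEEE CVPR Workshops*, 2008.

[8] F. Mémoli. Some properties of Gromov–Hausdorff distances. *Discrete & Computational Geometry* 48, 2012.

[9] F. Mémoli and G. Sapiro. A theoretical and computational framework for isometry invariant recognition of point cloud data. *Foundations of Computational Mathematics* 5, 2005.

[10] M. L. Minsky. *Computation: Finite and Infinite Machines*. Prentice-Hall, 1967.

[11] OpenAI. Existential–universal real sentences in the counting hierarchy. Preprint, github.com/openai/math, 2026.

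[12] J. H. Reif, J. D. Tygar and A. Yoshida. Computability and complexity of ray tracing. *Discrete & Computational Geometry* 11, 1994.

[13] M. Schaefer and D. Štefankovič. Beyond the existential theory of the reals. arXiv:2210.00571.

[14] F. Schmiedl. Computational aspects of the Gromov–Hausdorff distance and its application in non-rigid shape matching. *Discrete & Computational Geometry* 57, 2017.
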